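\documentclass{amsart}

\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem*{prob}{Problem}

\begin{document}

\title[The orthogonality graph in large dimensions]{The Independence Number of the Orthogonality Graph in All Large Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the independence number of the orthogonality graph on $\{-1,1\}^n$, and all maximum independent sets, for every sufficiently large multiple $n$ of $4$.
This proves a conjecture of Frankl and Newman for all but finitely many $n$; it was known for $n=24$ and when $n/4$ is a prime power.
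The rank argument used for prime powers is replaced by entropy estimates and an analytic continuation in a correlation parameter.
\end{abstract}

\maketitle

\section{Introduction}

Two vectors of $\{-1,1\}^n$ are joined in the \textit{orthogonality graph} $\Omega_n$ when their inner product vanishes, that is, when their Hamming distance $d$ equals $n/2$.
The chromatic number of this graph governs the classical communication needed to imitate certain measurements on entangled qubits \cite{BCT,BCW,Galliard}.
Only the case $n=4t$ is of interest, since $\Omega_n$ is otherwise edgeless or bipartite.
For a vertex $c$ with antipode $\bar c$, put
\[
B(c)=\{x : d(x,c)\le t-1,\ d(x,c)\equiv t-1 \!\!\pmod 2\}.
\]
If $d(c,c')$ is odd, then
\begin{equation}\label{extremal}
B(c)\cup B(\bar c)\cup B(c')\cup B(\bar c')
\end{equation}
is an independent set of size
\[
a_n:=4\sum_{i=0}^{t-1}\binom{n-1}{i}.
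\]
This example goes back to Frankl \cite{Frankl} and Galliard \cite{Galliard}.
A conjecture of Frankl (see \cite[p.~275]{FR}) and Newman \cite{Newman} states that $\alpha(\Omega_n)=a_n$ for all $t$.
Rank arguments modulo a prime prove it when $t$ is an odd prime power (Frankl \cite{Frankl}) and when $t$ is a power of $2$ (Ihringer and Tanaka \cite{IT}).
Semidefinite programming had earlier settled $n=16$ \cite{KP}, and it also settles $n=24$, as reported in \cite{IT}.

For general $t$, even the exponential growth rate of $\alpha(\Omega_n)$ appears to have been unknown.
Frankl and R\"odl \cite{FR} obtained the bound $1.99^n$, whereas $a_n=(1.754\ldots+o(1))^n$.
The reductions to the prime case by Keevash and Long \cite{KL} and by Kupavskii, Sagdeev and Zakharov \cite{KSZ} lose a constant factor in the exponent of the density; see \cite{AKKR} for a recent account.
Exact results without arithmetic conditions are available in other ranges, for instance for a bounded forbidden intersection \cite{EKL} and for a forbidden distance $n-O(\sqrt n)$ \cite{JY}.
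We remove the arithmetic condition for the distance $n/2$.

\begin{thm}
There is an $n_0$ such that $\alpha(\Omega_n)=a_n$ for every $n\ge n_0$ divisible by $4$.
For these $n$, the maximum independent sets of $\Omega_n$ are exactly the sets \eqref{extremal}.
\end{thm}

Covering $\Omega_n$ by random translates of \eqref{extremal}, we get $2^n/a_n\le\chi(\Omega_n)\le\lceil n2^n/a_n\rceil$ for these $n$.
Hence $\chi(\Omega_n)=(3^{3/4}/2+o(1))^n$ along all multiples of $4$.

The proof locates the centre $c$ with increasing precision.
Several ingredients are borrowed.
The encoding in Lemma~\ref{gap} adapts an idea of Rao and Yehudayoff \cite{RY}.
Our couplings are built one coordinate at a time, as in Marton's work \cite{Marton}, and the use of erasures in Section~\ref{sec:coupling} is in the spirit of \cite{PW,Sam}.
The first half of the proof of Proposition~\ref{stability} follows the junta method of Dinur and Friedgut \cite{DF} and of Ellis, Keller and Lifshitz \cite{EKL}.

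\section{Proof of the Theorem}

\subsection{Notation and tools}

We identify the vertices with the elements of $Q_n=\{0,1\}^n$ and with the subsets of $[n]$.
The \emph{translations} $x\mapsto x\triangle c$ are automorphisms of $\Omega_n$.
Call $\cF,\cG\subseteq Q_n$ \emph{compatible} if $d(x,y)$ is even and different from $2t$ for all $x\in\cF$ and $y\in\cG$.
Logarithms are natural, $h$ is the binary entropy function, and $h_0=h(1/4)$.
Let $\cL_\ell$ be the layer of sets of size $t+\ell$, and put $N=|\cL_0|$ and $R=|B(c)|=a_n/4$.
Then
\begin{equation}\label{sizes}
|\cL_\ell|\le 3^\ell N\quad(\ell\in\mathbb Z),\qquad N/4\le|\cL_{-1}|\le R\le N=e^{(h_0+o(1))n}.
\end{equation}
Points $x\in\cL_\ell$ and $y\in\cL_{\ell'}$ are at distance $2t$ exactly when $|x\cap y|=(\ell+\ell')/2$.
We write $\pi_p$ for the $p$-biased product measure on any set of coordinates, and $\pi=\pi_{1/4}$.
Asymptotic notation refers to $n\to\infty$, and we pass to subsequences freely.

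Besides standard facts on entropy and concentration of measure, we use three results.
\begin{itemize}
\item[(FR)] Frankl and R\"odl \cite[Theorem 1.5]{FR}; see also \cite{DK}.
For every $\xi>0$ there is a $\gamma>0$ with the following property.
If $\cU,\cV\subseteq Q_m$ satisfy $\pi(\cU)\pi(\cV)>e^{-\gamma m}$, and $r$ is an integer with $\xi m\le r\le(1/4-\xi)m$, then $|u\cap v|=r$ for some $u\in\cU$ and $v\in\cV$.
\item[(F)] Friedgut \cite{Friedgut}, combined with Russo's formula.
For every $\xi>0$ there is a $j(\xi)$ with the following property.
If $\cU$ is an up-set, $p\in[1/3,1/2]$ and $\frac{d}{dp}\pi_p(\cU)\le6$, then $\pi_p(\cU\triangle\mathcal J)\le\xi$ for some family $\mathcal J$ depending on at most $j(\xi)$ coordinates.
\item[(KK)] Kruskal and Katona, in the form of \cite[Problem 13.31]{Lovasz}.
The members of a family of $\binom uk$ sets of size $k$, where $u\ge k$ is real, contain at least $\binom u{k'}$ sets of size $k'\le k$.
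\end{itemize}

\subsection{A coarse approximation}

We first show that if compatible distributions have total entropy above $n\log2$, then they almost avoid a whole interval of distances.

\begin{lem}\label{gap}
For every $\beta>0$ there is a $\delta>0$ such that the following holds for large $n$.
If $X,Y$ are independent and their laws $\mu,\nu$ have compatible supports, then
\[
\Pr\bigl[\,|d(X,Y)-2t|\le\delta n\ \text{ and }\ \mu(X)\nu(Y)\le2^{-(1+\beta)n}\bigr]\le e^{-\delta n}.
\]
\end{lem}

\begin{proof}
Since $Y$ may be replaced by $\bar Y$, it suffices to treat pairs with $2t-\delta n\le d(x,y)<2t$, which we call \emph{near}.
Choose $\gamma$ small in terms of $\beta$, and $\delta$ small in terms of $\gamma$.

Call a position $j$ \emph{balanced} for $y$ if $\Pr[Y_j=1\mid Y_{<j}=y_{<j}]\in[\gamma,1-\gamma]$, and let $J(y)$ be the set of these positions.
Exposing $Y$ bit by bit gives $\E[\nu(Y)^{-1/2}2^{-|J(Y)|/2}]\le(1+\sqrt\gamma)^n$.
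So, apart from an event of exponentially small probability,
\begin{equation}\label{balanced}
\nu(Y)\ge2^{-|J(Y)|-\beta n/2}.
\end{equation}

For $x$ in the support of $\mu$ and a binary word $w$, let $g_x(w)$ be the least non-negative value of $2t-d(x,y')$ over all $y'$ in the support of $\nu$ that begin with $w$.
It is $\infty$ if there is no such value.
Thus $g_x(w)=\min\{g_x(w0),g_x(w1)\}\ge2$.
Call $j$ \emph{tied} for $(x,y)$ if $g_x(y_{<j}0)=g_x(y_{<j}1)$.
Let $U$ count the positions that are balanced but not tied, and let $V$ count the $j$ with $g_x(y_{\le j})>g_x(y_{<j})$.
For a near pair we have $V\le\delta n$.
For fixed $x$, each position counted by $U$ is also counted by $V$ with conditional probability at least $\gamma$.
Hence $\E[2^{-V}(1-\gamma/2)^{-U}]\le1$, and near pairs with $U\ge\gamma n$ have probability at most $2^{\delta n}e^{-\gamma^2n/2}$.

Now fix $y$.
We claim that a point $x$ near to $y$ is determined by $d(x,y)$, the set $J'$ of balanced tied positions, and the entries of $x$ outside $J'$.
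Suppose that $x\ne x'$ share these data, and let $j\in J'$ be the last position where they differ, say $x_j=y_j\ne x'_j$.
Then $x_{\le j}$ and $x'_{\le j}$ are equally far from $y_{\le j}$.
Therefore $g_x(y_{\le j})=g_{x'}(y_{\le j})=:g<\infty$.
Moreover, $d(x,y')=d(x',y')+2$ whenever $y'$ begins with $w=y_{<j}\bar y_j$.
As $j$ is tied for $(x',y)$, we have $g_{x'}(w)=g$, and so $g_x(w)\le g-2$.
This contradicts the fact that $j$ is tied for $(x,y)$, and proves the claim.

Consequently, at most $ne^{h(\gamma)n}2^{n-|J(y)|+\gamma n}$ points $x$ are near to $y$ and have $U<\gamma n$.
If $y$ satisfies \eqref{balanced}, those with $\mu(x)\nu(y)\le2^{-(1+\beta)n}$ have total $\mu$-measure at most $ne^{h(\gamma)n}2^{(\gamma-\beta/2)n}$.
This is exponentially small.
\end{proof}

A pair $(z,z')$ in $Q_n$ is \emph{$\rho$-correlated} if $z$ is uniform and $z'$ arises from $z$ by flipping each bit independently with probability $(1-\rho)/2$.
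The next lemma says that mass cannot cross a gap as $\rho$ varies.

\begin{lem}\label{analytic}
For each $n$, let $\mu_z$ and $\nu_z$ $(z\in Q_n)$ be measures on $Q_n$ of mass at most $1$.
Let $\zeta_{n,\rho}$ be the image of $\E[\mu_z\times\nu_{z'}]$ under $(x,y)\mapsto1-2d(x,y)/n$, where $(z,z')$ is $\rho$-correlated.
Suppose that, for some fixed $\delta,\rho_0\in(0,1)$,
\[
\zeta_{n,\rho}([-\delta,\delta])\to0\ \text{ if }|\rho|<1,\qquad
\zeta_{n,\rho}([-1,0])\to0\ \text{ if }|\rho|<\rho_0.
\]
Then $\zeta_{n,\rho}([-1,0])\to0$ for every $\rho\in(-1,1)$.
\end{lem}

\begin{proof}
In $\pm1$ coordinates, $1-2d(x,y)/n=\langle x,y\rangle/n$.
Put $f(z)=\int(x/\sqrt n)^{\otimes k}\,d\mu_z(x)$, and define $f'$ in the same way from $\nu_z$.
These vectors have norm at most $1$.
By the Fourier--Walsh expansion, the $k$th moment of $\zeta_{n,\rho}$ is
\[
\E\langle f(z),f'(z')\rangle=\sum_{S\subseteq[n]}\rho^{|S|}\langle\hat f(S),\hat f'(S)\rangle .
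\]
By Parseval's identity, this polynomial is bounded by $1$ on the complex unit disc.
By Montel's theorem, every subsequence has a further subsequence along which all moments converge to holomorphic functions on the open disc.
For real $\rho$, the measures then converge weakly to a measure $\zeta_\rho$ supported on $\delta\le|x|\le1$.

The function $f_j(\rho)=\int x(1-x^2)^j\,d\zeta_\rho(x)$ extends holomorphically to the disc, where $|f_j|\le2^j$.
On $(-1,1)$ we have $|f_j|\le(1-\delta^2)^j$.
Apply the two-constants theorem \cite[Section 4.3]{Ransford} in the upper and lower half-discs.
The harmonic measure of the diameter tends to $1$ at its interior points, so $|f_j|\le(1-\delta^2/2)^j$ on a complex neighbourhood of $(-1,1)$ that does not depend on $j$.
Since $\operatorname{sign}x=\sum_j4^{-j}\binom{2j}{j}x(1-x^2)^j$ for $0<|x|\le1$, the function
\[
2\zeta_\rho([-1,0])=\zeta_\rho([-1,1])-\sum_{j\ge0}4^{-j}\binom{2j}jf_j(\rho)
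\]
is real analytic on $(-1,1)$.
It vanishes near $0$, and hence everywhere.
\end{proof}

\begin{prop}\label{coarse}
Let $\cF,\cG$ be compatible and of size at least $e^{(h_0-o(1))n}$.
Then some Hamming ball of radius $(1/4+o(1))n$ contains at least $e^{(h_0-o(1))n}$ points of $\cF$.
\end{prop}

\begin{proof}
Otherwise there is an $\eps\in(0,1/10)$ such that, along a subsequence,
\begin{equation}\label{noball}
\text{every ball of radius $(\tfrac14+\eps)n$ contains at most $e^{(h_0-\eps)n}$ points of $\cF$.}
\end{equation}
Fix $\beta>0$, small in terms of $\eps$ and with $1/\beta$ an integer, and take $\delta$ from Lemma~\ref{gap}.

\smallskip
\emph{Step 1: removing far pairs.}
Complementing all members of $\cG$ if necessary, assume that at least half of the pairs in $\cF\times\cG$ have distance below $2t$.
Call a pair \emph{far} if its distance exceeds $2t+\delta n$.
Let $m=\lceil\beta n\rceil$.
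Choose $m$ coordinates and $m$ bits independently and uniformly, and keep only the points with these bits in these coordinates.
A pair survives with probability $2^{-m}(1-d(x,y)/n)^m$.
If $P$ pairs and $P'$ far pairs survive, then
\[
\E\bigl[P-\tfrac14(1-2\delta)^{-m}P'\bigr]\ge4^{-m-1}|\cF||\cG|.
\]
After passing to subfamilies we may thus assume that $|\cF|,|\cG|\ge e^{(h_0-2\beta)n}$, and that the proportion of far pairs is at most $4(1-2\delta)^m$.

\smallskip
\emph{Step 2: coupling with a uniform point.}
Let $X$ be uniform on $\cF$.
We generate bits $z_1,\dots,z_n$ in turn.
Given $z_{<l}$, put
\[
a_l=\Pr[X_l=1\mid z_{<l}],\qquad p_l=\min\{a_l,1-a_l\}.
\]
Obtain $z_l$ from $X_l$ and fresh randomness so that, given $z_{<l}$, it is uniform and $\Pr[z_l\ne X_l]=1/2-p_l$.
Explicitly, the less likely value of $X_l$ is always copied, and the other is flipped with probability $(1-2p_l)/(2-2p_l)$.
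Then $z$ is uniform on $Q_n$.
Let $\mu_i$ be the law of $X$ given $z_{\le i}$, and set
\[
\iota(p)=h(p)-\tfrac12h(2p)\in[0,\log2],\qquad e_i=\log|\cF|-\sum_{l\le i}\iota(p_l).
\]
We claim that, for any $i=i(n)$,
\begin{equation}\label{flat}
-\log\mu_i(X)=e_i+o(n)\quad\text{with probability }1-o(1).
\end{equation}
By Bayes' rule, $\log\mu_i(X)=-\log|\cF|+\sum_{l\le i}\xi_l$, where $\xi_l=\log(2\Pr[z_l\mid X_l,z_{<l}])$.
Here $\E[\xi_l\mid z_{<l}]=\iota(p_l)$.
Write $\E_l$ for expectation given $(X,z_{<l})$.
Then $\E_l\xi_l$ lies in $[0,\log 2]$ and depends on $X$ only through $X_l$.
So it equals $\iota(p_l)+b_l(X_l-a_l)$, where $b_l\in[-1,1]$ is determined by $z_{<l}$.
Also $X_l-a_l=(2-2p_l)(\E_lz_l-1/2)$.
Hence
\[
\xi_l-\iota(p_l)=(\xi_l-\E_l\xi_l)+b_l(2-2p_l)(z_l-\tfrac12)-b_l(2-2p_l)(z_l-\E_lz_l).
\]
Each of the three terms is a martingale difference sequence of bounded variance, and \eqref{flat} follows from Chebyshev's inequality.

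Whenever $z_l$ equals the more likely value of $X_l$, it determines $X_l$.
This happens with conditional probability $1/2$.
So with probability $1-o(1)$ the support of $\mu_n$ has at most $2^{n/2+o(n)}$ points, and \eqref{flat} gives
\begin{equation}\label{end}
e_n\le\tfrac n2\log2+o(n)\quad\text{with probability }1-o(1).
\end{equation}

We still have to choose the order of the coordinates.
Take it uniformly at random, and let $i\le\eps n/10$.
As $\mu_i\le2^i/|\cF|$, condition \eqref{noball} shows that every ball of radius $(1/4+\eps)n$ has $\mu_i$-measure $o(1)$.
Apply this to the ball centred at the coordinatewise majority of $\mu_i$.
It follows that the minority probabilities of the $n-i$ unused coordinates have average at least $1/4+\eps/2$.
Hence $p_{i+1}\ge1/4+\eps/4$ with probability at least $\eps$.
We fix an order for which
\begin{equation}\label{order}
\E\bigl|\{l\le\eps n/10: p_l\ge1/4+\eps/4\}\bigr|\ge\eps\lfloor\eps n/10\rfloor.
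\end{equation}
Using the same order, apply the construction to a uniform point $Y$ of $\cG$, obtaining $z'$, $p'_l$, $\nu_i$ and $e'_i$.
Let $(z,z')$ be $\rho$-correlated, with $X$ and $Y$ drawn independently from $\mu_n$ and $\nu_n$.
Let $d_i$ be the mean distance under $\mu_i\times\nu_i$.

\smallskip
\emph{Step 3: an upper bound.}
Call the numbers $\lfloor k\beta n\rfloor$, $0\le k\le1/\beta$, \emph{checkpoints}.
Fix a checkpoint $i$ and an integer $k'$.
Consider $\mu_i$ multiplied by the indicator of $e_i\ge k'\beta n$, and $\nu_i$ multiplied by the indicator of $e'_i\ge(\log2+\beta-k'\beta)n$.
These measures satisfy the first hypothesis of Lemma~\ref{analytic}, by \eqref{flat} and Lemma~\ref{gap}.
The law of $(z,z')$ has density at most $(1+|\rho|)^n$ with respect to an independent pair.
So by Step 1 they also satisfy the second hypothesis.

Only boundedly many pairs $(i,k')$ matter.
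Thus, for each fixed $\rho\in(-1,1)$, with probability $1-o(1)$ every checkpoint with $e_i+e'_i\ge(\log2+2\beta)n$ has $d_i\le n/2+o(n)$.

Let $\tau$ be the first checkpoint with $e_\tau+e'_\tau\le(\log2+4\beta)n$.
It exists with probability $1-o(1)$ by \eqref{end}; otherwise put $\tau=n$.
Since $0\le\iota\le\log2$ and $2h_0-\log2>0.4$, we have $\tau\ge\eps n/10$ and $e_\tau+e'_\tau\ge(\log2+2\beta)n$.
With $\kappa=\frac52\log3$ we obtain
\begin{equation}\label{upper}
\E[e_\tau+e'_\tau+\kappa d_\tau]\le(\log2+\kappa/2+4\beta+o(1))n.
\end{equation}

\smallskip
\emph{Step 4: a lower bound.}
The time $\tau$ is a stopping time for the filtration generated by $(z_{\le i},z'_{\le i})$, and $\mu_i,\nu_i$ are the conditional laws of $X,Y$ in this filtration.
Let $\alpha_l=\mu_\tau(x_l=1)$ and $\alpha'_l=\nu_\tau(y_l=1)$.

A coordinate $l>\tau$ contributes
\[
\alpha_l(1-\alpha'_l)+\alpha'_l(1-\alpha_l)\ge\alpha_l(1-\alpha_l)+\alpha'_l(1-\alpha'_l)
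\]
to $d_\tau$.
For $l\le\tau$ we use $|x_l-y_l|\ge|z_l-z'_l|-|x_l-z_l|-|y_l-z'_l|$.
Given the first $l-1$ steps, the right side has mean $p_l+p'_l-(1+\rho)/2$.
Therefore
\[
\E d_\tau\ge\E[w+w']-\tfrac{1+\rho}2n,\qquad\text{where}\quad w=\sum_{l\le\tau}p_l+\sum_{l>\tau}\alpha_l(1-\alpha_l)
\]
and $w'$ is defined likewise.
Given $X_{<l}$, the bit $X_l$ is independent of $(z_{<l},z'_{<l})$.
So the chain rule gives
\[
\log|\cF|=\sum_lH(X_l\mid X_{<l})\le\E\Bigl[\sum_{l\le\tau}h(p_l)+\sum_{l>\tau}h(\alpha_l)\Bigr].
\]
Writing $\log|\cF|=\frac52\log|\cF|-\frac32\log|\cF|$ in the definition of $e_\tau$, we find
\[
\E[e_\tau+\kappa w]\ge\tfrac52\log|\cF|+\E\Bigl[\sum_{l\le\tau}\varphi_1(p_l)+\sum_{l>\tau}\varphi_2(\alpha_l)\Bigr],
\]
where
\[
\varphi_1(p)=\kappa p-\tfrac52h(p)+\tfrac12h(2p),\qquad\varphi_2(a)=\kappa a(1-a)-\tfrac32h(a).
\]

Put $\varphi_0=\varphi_1(1/4)=\frac12\log2+\frac\kappa4-\frac52h_0=-0.372\ldots$.
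The function $\varphi_1$ is strictly convex on $[0,3/8]$ and concave on $[3/8,1/2]$.
Moreover $\varphi_1'(1/4)=0$ and $\varphi_1(1/2)-\varphi_0=\frac14\log(4^4/3^5)>0$.
So $1/4$ is its unique minimizer.
From $h(a)\le\log2-2(a-1/2)^2$ and $\kappa<3$ we get $\varphi_2\ge\frac\kappa4-\frac32\log2=-0.353\ldots>\varphi_0$.

Hence $\E[e_\tau+\kappa w]\ge(\frac12\log2+\frac\kappa4-5\beta)n$, and the same holds for $Y$.
For $X$, inequality \eqref{order} adds a further $\eps_1n$, where $\eps_1>0$ depends only on $\eps$.
Altogether,
\[
\E[e_\tau+e'_\tau+\kappa d_\tau]\ge\bigl(\log2+\kappa/2+\eps_1-10\beta-\kappa(1+\rho)/2\bigr)n.
\]
This contradicts \eqref{upper} when $\beta$ and $1+\rho$ are small enough.
\end{proof}

\subsection{Couplings with small intersection}\label{sec:coupling}

Let $X$ be a random point of a cube of any dimension $n$.
Write $D(X)$ for the relative entropy of its law with respect to $\pi$, and $D(a)$ for that of a single bit with mean $a$.
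Then
\begin{equation}\label{bit}
D(a)\ge(2a-1)^+\log3\qquad\text{and}\qquad D(a)\ge2(a-1/4)^2.
\end{equation}
The first inequality holds because $D(a)-(2a-1)\log3$ is the relative entropy with respect to the bias $3/4$.
The second is Pinsker's inequality.

Let $g(s)=\E_SD(X_S)$, where $S$ contains each coordinate independently with probability $s$.
The derivative $g'(s)=\sum_i\E D(\Pr[X_i=1\mid X_{S\setminus\{i\}}])$ is non-decreasing by Jensen's inequality.
So $g$ is convex and $g(s)/s$ is non-decreasing.
In particular,
\begin{equation}\label{shearer}
g(s)\le sD(X).
\end{equation}

From now on $S$ has density $\sigma=1-\theta$, where $\theta=1/100$.
Put $\sigma'=\theta/2$ and
\begin{gather*}
a_i=\Pr\bigl[X_i=1\bigm|S\cap[i-1],\,X_{S\cap[i-1]}\bigr],\qquad\Gamma(X)=\frac{g(\sigma+\sigma')}{\sigma+\sigma'},\\
\psi_s(a)=(a-s)^++\theta\,\mathbf 1\{|a-s|\le\theta\},\qquad\Psi_s(X)=\sum_i\E\psi_s(a_i).
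\end{gather*}
By the chain rule,
\begin{equation}\label{chain}
\sum_i\E D(a_i)=g(\sigma)/\sigma\le\Gamma(X)\le D(X).
\end{equation}

\begin{lem}\label{couple}
Let $X,Y$ be random points of $Q_n$, let $0.4\le s\le0.6$, and put $\Psi=\Psi_s(X)+\Psi_{1-s}(Y)$.
\begin{enumerate}
\item[(i)] Some coupling of $X$ and $Y$ has $\E|X\cap Y|\le\Psi$.
\item[(ii)] Suppose that $D(X)$, $D(Y)$ and the integer $r$ are $o(n)$, and that $r\to\infty$.
If $|x\cap y|\ne r$ for all $x,y$ in the respective supports, then $\Psi\ge(1-o(1))r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q=0$ for (i) and $q=20r/n$ for (ii).
Let $T$ contain each coordinate outside $S$ independently with probability $q/\theta$.
We build a set $z\subseteq[n]\setminus T$ one coordinate at a time.
Given $T$ and the past, a coordinate $i\notin T$ falls into one of three cases:
\[
i\in S\text{ and }X_i=1;\qquad i\notin S;\qquad i\in S\text{ and }X_i=0.
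\]
Their probabilities are $(1-\theta')a_i$, $\theta'$ and $(1-\theta')(1-a_i)$, where $\theta'=(\theta-q)/(1-q)\le\theta$.
Using fresh randomness, put $i$ into $z$ with total probability $s$, exhausting the cases in the listed order.

The conditional probability that $i\in X\setminus z$ is $a_i-s$ if $(1-\theta')a_i\ge s$, and it is $0$ if $(1-\theta')a_i+\theta'\le s$.
In the remaining case it is at most $\theta$, and $|a_i-s|\le\theta$.
So it is always at most $\psi_s(a_i)$.

A coordinate outside $S\cup T\cup z$ must lie in $P=\{i:a_i\ge0.39\}$, a set determined by $(S,X_S)$.
Put $\cH=(S,X_{S\cup P})$.
Then $(\cH,T,z)$ determines $X$ outside $T\cup z$.
Given $\cH$, the point $X$ is independent of $(T,z)$.

Do the same for $Y$ with $1-s$ in place of $s$, obtaining $(\cH',T',z')$.
The pairs $(T,z)$ and $(T',[n]\setminus(T'\cup z'))$ have the same law.
We make them equal, and let the two constructions be independent given this common value.
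Put $W=(\cH,\cH',T,z)$.
Given $W$, the points $X$ and $Y$ are independent, with the same laws as given $\cH$ and $\cH'$, respectively.
The sets $X\cap z'$ and $Y\cap z$ are determined by $W$.
The sum $F$ of their sizes has mean at most $\Psi$.
Moreover,
\[
|(X\cap Y)\setminus T|=u(X)+v(Y)\le F,
\]
where $u(x)=|x\cap(Y\cap z)|$ and $v(y)=|y\cap(X\cap z')|$.
This proves (i).

For (ii), we have $\E|P|=O(D(X))=o(n)$ by \eqref{bit} and \eqref{chain}.
The conditional law of $X_{[n]\setminus S}$ given $\cH$ has expected relative entropy at most $D(X)+\E|P|\log2=o(n)$.
Apply \eqref{shearer} to this law.
It shows that the law of $X_T$ given $W$ has expected relative entropy $(q/\theta)\,o(n)=o(r)$.
The same holds for $Y_T$.

Suppose that $\Psi\le(1-2\xi)r$ for a fixed $\xi>0$.
Then $F\le(1-\xi)r$ with probability at least $\xi$.
So we can fix a value of $W$ for which $F\le(1-\xi)r$, $|T|=(20+o(1))r$, and both relative entropies on $T$ are $o(r)$.
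The supports of $X_T$ and $Y_T$ then have $\pi$-measure $e^{-o(r)}$.
Since $u$ and $v$ take at most $r+1$ values, this remains true after restricting to suitable values $u(X)=u_0$ and $v(Y)=v_0$.
As $\xi r\le r-u_0-v_0\le r$, (FR) yields points of the two supports that meet in exactly $r-u_0-v_0$ elements of $T$.
They meet in $r$ elements in total, a contradiction.
\end{proof}

Up to the small extra term in $\psi_{1/2}$, inequalities \eqref{bit} and \eqref{chain} bound $2\Psi_{1/2}(X)\log3$ by $\Gamma(X)$.
We gain a constant factor unless $X$ is noticeably closer to some other centre than to the origin.

\begin{lem}\label{gain}
There is an absolute constant $\kappa_0\in(0,1)$ such that, for $0\le\lambda\le1$,
\[
2\Psi_{1/2}(X)\log3\le(1-\kappa_0\lambda)\Gamma(X)+M,\qquad\text{where }M=\max_{c}\log\E e^{\lambda(|X|-d(X,c))}\ge0.
\]
\end{lem}

\begin{proof}
Put $G=g(\sigma)/\sigma$, $\Gamma=\Gamma(X)$ and $E=\sum_i\E(2a_i-1)^+$.
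By \eqref{bit},
\[
4\psi_{1/2}(a)\log3\le D(a)+(2a-1)^+\log3.
\]
(For $|a-1/2|\le\theta$, use $D(a)>0.11>0.06\log3$.)
Thus $2\Psi_{1/2}(X)\log3\le\frac12(G+E\log3)$, and also $E\log3\le G\le\Gamma$.

Let $S'$ contain each coordinate outside $S$ independently with probability $1/2$, and let
\[
I=I(X_S;X_{S'}\mid S,S')=g(\sigma+\sigma')-g(\sigma)-g(\sigma').
\]
By convexity, the slope of $g$ on $[\sigma',\sigma]$ is at most its slope on $[\sigma,\sigma+\sigma']$.
This gives $\sigma'I\le\sigma(\sigma+\sigma')(\Gamma-G)$, so $G\le\Gamma-\sigma'I$.

Given $S$ and $S'$, the set $c=\{i\in S':a_i>1/2\}$ is a function of $X_S$.
The quantity $|X|-d(X,c)=\sum_{i\in c}(2X_i-1)$ has mean $\sigma'E$.
Apply the Gibbs inequality $\E_\mu\phi\le D(\mu\|\nu)+\log\E_\nu e^\phi$, where $\mu$ is the law of $(X_S,X_{S'})$ and $\nu$ is the product of its two marginals.
Averaging over $S$ and $S'$ gives $\lambda\sigma'E\le I+M$.

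It follows that $(\log3+\lambda\sigma'^2)E\le\Gamma+\sigma'M$, and so $E\log3\le(1-\lambda\sigma'^2/2)\Gamma+M$.
We may take $\kappa_0=\sigma'^2/4$.
\end{proof}

For a distribution on one layer, $D(X)$ contains a term $\frac12\log n$, which is absent from $\Gamma(X)$.

\begin{lem}\label{layer}
Let $X$ be uniform on a subset of $\cL_\ell$ of size $e^{-\Delta}N$, and put $K=\Delta+\ell\log3$.
Then $K\ge0$ and $D(X)\le K+O(\log n)$.
If $K=O(L)$ and $L\to\infty$, then $\Gamma(X)\le K+o(L)$.
\end{lem}

\begin{proof}
We have $K\ge0$ by \eqref{sizes}.
Since $\pi(\cL_0)$ has order $n^{-1/2}$, the law of $X$ is at most $O(\sqrt n\,e^K)$ times $\pi$.
This bounds $D(X)$.
On $m$ coordinates, every layer has $\pi$-measure $O((m+1)^{-1/2})$.
So if $m$ coordinates are deleted, the law of the others is at most $O(e^K\sqrt{n/(m+1)})$ times $\pi$.
For $m$ binomial with parameters $n$ and $\xi$ we have $\E[n/(m+1)]\le1/\xi$.
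Therefore $g(1-\xi)\le K+O_\xi(1)$.
Finally, $\Gamma(X)\le g(1-\xi)/(1-\xi)$ for every $\xi\in(0,\sigma']$.
\end{proof}

\subsection{Locating the centre}

A dense family of radius about $t$ forces compatible families in higher layers to be small.

\begin{prop}\label{cross}
There is an $\eta\in(0,1)$ with the following property.
If $1/\eta\le\ell\le t$ and $|\ell'|\le\eta\ell$, and if $\cF\subseteq\cL_\ell$ and $\cG\subseteq\cL_{\ell'}$ are compatible, then $\min\{|\cF|,|\cG|\}<e^{-\eta\ell}N$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of examples with $\ell\to\infty$, $\ell'=o(\ell)$ and $|\cF|,|\cG|\ge e^{-o(\ell)}N$.
The intersection size $r=(\ell+\ell')/2$ does not occur between $\cF$ and $\cG$.

Suppose first that $\ell=o(n)$, and let $X,Y$ be uniform on $\cF,\cG$.
Lemma~\ref{layer} gives $\Gamma(X)\le(\log3+o(1))\ell$ and $\Gamma(Y)=o(\ell)$.
We have $\psi_{0.6}(a)\le0.9(a-1/2)^+$ and $\psi_{0.4}(a)=O(D(a))$.
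By \eqref{bit} and \eqref{chain},
\[
\Psi_{0.6}(X)+\Psi_{0.4}(Y)\le(0.45+o(1))\ell.
\]
This contradicts Lemma~\ref{couple}(ii).

Now suppose that $\ell/n$ is bounded away from $0$.
By Proposition~\ref{coarse}, some translate $\pi^c$ of $\pi$ satisfies $\pi^c(\cF)=e^{-o(n)}$.
Also $\pi(\cG)=e^{-o(n)}$.
Under $\pi^c$, the size of a set is exponentially concentrated around $t+|c|/2$.
Hence $|c|=2\ell+o(n)$.

Let $\cU$ consist of those $u\subseteq c$ for which $\{x\setminus c:x\in\cF,\ x\cap c=u\}$ has $\pi$-measure at least $\pi^c(\cF)/2$.
Then $\pi_{3/4}(\cU)\ge\pi^c(\cF)/2=e^{-o(n)}$.
Define $\cV$ from $\cG$ in the same way, so that $\pi(\cV)=e^{-o(n)}$.
By concentration of measure, a typical pair drawn from $\pi_{3/4}\times\pi$ is within distance $o(n)$ of $\cU\times\cV$.
So there are $u\in\cU$ and $v\in\cV$ with $|u\cap v|=\frac3{16}|c|+o(n)$.
It remains to realize the intersection size $r-|u\cap v|=\ell/8+o(n)$ on the other $n-|c|\ge n/2-o(n)$ coordinates.
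As $\ell/8\le n/32$, this is possible by (FR), a contradiction.
\end{proof}

For the rest of the proof, let $A$ be a maximum independent set of $\Omega_n$ within one of the two parity classes.
No edge joins the two classes, so it suffices to prove that $A=B(c)\cup B(\bar c)$ for some $c$ when $n$ is large.
The set $A$ is compatible with itself and has $|A|\ge2R$.
It is closed under complementation, because $x$ and $\bar x$ have the same neighbours.
Thus at least $R$ of its points lie within distance $2t$ of any given vertex.
We put $\omega=(2+\kappa_0)/(2+2\kappa_0)<1$.

\begin{prop}\label{tails}
After a translation, $|A\cap\cL_\ell|=O(e^{-\eta|\ell|}N)$ uniformly for $\ell\le t$.
\end{prop}

\begin{proof}
Let $e^{-\Delta(c,\ell)}N$ be the number of points of $A$ at distance $t+\ell$ from $c$.
By \eqref{sizes}, $\Delta(c,\ell)\ge-\ell\log3$.
Put
\[
\Lambda=\min_{c,\ell}\max\{1,|\ell|,\Delta(c,\ell)\},\qquad L=\Lambda/\eta.
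\]
Proposition~\ref{coarse} gives $L=o(n)$.
For a centre $c$ attaining the minimum, Proposition~\ref{cross} gives $\Delta(c,\ell)>\eta\ell$ for $L\le\ell\le t$.
So it suffices to show that $L$ is bounded.

Suppose that $L\to\infty$.
For the same centre, only $o(N)$ points of $A$ have $\ell<-L$ or $L\le\ell\le t$.
Hence $\Delta(c,\ell)\le O(\log L)$ for some $|\ell|\le L$.
For fixed $\lambda\in(0,1/2]$, it follows that
\[
\Phi(\lambda):=\min_{c}\min_{\ell\le L}\bigl(\Delta(c,\ell)+\lambda\ell\bigr)\le\lambda L+o(L).
\]
Let $(c,\ell)$ now attain this minimum, and translate so that $c=\emptyset$.
Put $\Delta=\Delta(c,\ell)$ and $K=\Delta+\ell\log3$.
Then
\begin{equation}\label{K}
0\le K=\Phi(\lambda)+(\log3-\lambda)\ell=O(L).
\end{equation}
Let $X$ be uniform on $A\cap\cL_\ell$.
For every $c'$,
\[
\E e^{\lambda(|X|-d(X,c'))}\le1+\sum_{\ell'<\ell}e^{\Phi(\lambda)-\Delta(c',\ell')-\lambda\ell'}.
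\]
Each summand is at most $\min\{1,e^{\Phi(\lambda)+(\log3-\lambda)\ell'}\}$, so the right side is $O(L)$.
Thus $M=o(L)$ in Lemma~\ref{gain}.

No two members of $A\cap\cL_\ell$ meet in exactly $\ell$ elements.
If $\ell\to+\infty$, Lemma~\ref{couple}(ii) therefore gives $2\Psi_{1/2}(X)\ge\ell-o(L)$.
If $\ell$ is bounded above, this inequality is trivial.
By Lemmas~\ref{gain} and~\ref{layer},
\[
\ell\log3\le(1-\kappa_0\lambda)K+o(L).
\]
Hence $\Delta\ge\kappa_0\lambda K-o(L)$ and $K\ge\ell-o(L)$.
Consequently,
\begin{equation}\label{slope}
(1+\kappa_0)\lambda\ell\le\Phi(\lambda)+o(L).
\end{equation}
For $\lambda\le1/4$ this gives $\Phi(2\lambda)\le\Phi(\lambda)+\lambda\ell\le2\omega\Phi(\lambda)+o(L)$.
Iterating from $\lambda=2^{-j}$, we get $\Phi(1/2)\le\omega^{j-1}L/2+o(L)$ for each fixed $j$.
Therefore $\Phi(1/2)\le o(L)$.
For $\lambda=1/2$, inequalities \eqref{K} and \eqref{slope} now give $|\ell|=o(L)$, and then $\Delta\le o(L)$.
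This contradicts the definition of $\Lambda$.
\end{proof}

\begin{prop}\label{stability}
There is a vertex $c$ with $|B(c)\setminus A|=o(R)$.
\end{prop}

\begin{proof}
Translate as in Proposition~\ref{tails}.
Fix a small $\eps=2^{-i}$, and let $n$ be large in terms of $\eps$.
There is an integer $L=O(i)$ such that all but $\eps R$ of the points of $A$ of size at most $2t$ have size $t-1+k$ with $|k|\le L$.
Choose a constant $\alpha\in(0,1)$ such that these $2L+1$ layers contain at most $\eps R/\alpha$ vertices.
Put $j=L+j(\alpha/10)$, with $j(\cdot)$ as in (F).

For $J\subseteq[n]$, $w\subseteq J$ and $|k|\le L$, the \emph{cell} $(w,k)$ consists of all $x$ with $x\cap J=w$ and $|x|=t-1+k$.
Call a cell \emph{rich} if $A$ has density at least $\alpha/2$ in every subset of it obtained by fixing at most $j$ further coordinates.

Start with $J=\emptyset$.
Suppose that the cells of density at least $\alpha$ that are not rich contain more than $\eps R$ vertices in total.
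Then add to $J$ a witnessing set of coordinates for each of them.
This increases the sum over all cells of size times squared density by at least $5^{-j}(\alpha/2)^2\eps R$.
That sum never exceeds $\eps R/\alpha$, so the process stops with $|J|=O_\eps(1)$.
At that point all but $3\eps R$ of the points of $A$ of size at most $2t$ lie in rich cells.

We claim that for any two rich cells, possibly equal, and any $0\le r\le L$, there are points of $A$ in these cells that meet in exactly $r$ elements outside $J$.
Fix $r$ coordinates outside $J$ to be $1$, and delete them together with $J$.
This leaves two families of sets of size $t+O_\eps(1)$, and we need a disjoint pair.
Let $\cU$ be the up-set generated by either family.
By the mean value theorem, (F) applies at some $p\in[1/3,1/2]$; let $\mathcal J$ be the family it gives for $\xi=\alpha/10$.
By richness and the local LYM inequality, $\cU$ has conditional $\pi_p$-measure at least $\alpha/3$ for every setting of the coordinates on which $\mathcal J$ depends.
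Hence $\pi_p(\mathcal J)\ge0.7$, and $\pi_{1/2}(\cU)\ge\pi_p(\cU)>1/2$.
So some set lies in the first up-set while its complement lies in the second.
This proves the claim.

Let $W$ be the set of $w$ that occur in a rich cell, and let $k(w)$ be the largest $k$ for which $(w,k)$ is rich.
All these $k$ have the same parity.
The claim yields the distances $2t-2+k(w)+k(w')-2|w\cap w'|-2r$ in $A$ for $0\le r\le L$.
None of them is $2t$, so
\begin{equation}\label{junta}
k(w)+k(w')\le2|w\cap w'|\qquad(w,w'\in W).
\end{equation}
The rich cells with a given $w$ contain at most $(1+o(1))\pi(w)3^{k(w)}R$ vertices.
Therefore
\[
Z:=\sum_{w\in W}\pi(w)3^{k(w)}\ge1-4\eps.
\]

Translation by $c\subseteq J$ replaces $w$ by $w\triangle c$, and $k(w)$ by $k_c(w)=k(w)+d(w,c)-|w|$.
It preserves \eqref{junta} and each term of $Z$.
For $0\le\lambda\le1/2$, put
\[
\Phi(\lambda)=-\log\max_{c\subseteq J}\sum_{w\in W}\pi(w)3^{k(w)}e^{-\lambda k_c(w)}\le5\eps+\lambda L.
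\]
Given $\lambda$, translate so that $c=\emptyset$ attains the maximum.
Let $X\in W$ have law proportional to the summands, and put $\bar k=\E k(X)$.
Then $D(X)=\Phi(\lambda)+(\log3-\lambda)\bar k$, and $M=0$ in Lemma~\ref{gain}.
By \eqref{junta} and Lemma~\ref{couple}(i), we have $\bar k\le2\Psi_{1/2}(X)$.
Lemma~\ref{gain} now gives $\bar k\log3\le(1-\kappa_0\lambda)D(X)$.
In particular $D(X)\ge\bar k$, and
\[
\Phi(\lambda)\ge\kappa_0\lambda D(X)+\lambda\bar k\ge(1+\kappa_0)\lambda\bar k.
\]
For $\lambda=0$ this says that $Z\le1$.
For $\lambda\le1/4$, Jensen's inequality gives $\Phi(2\lambda)\le\Phi(\lambda)+\lambda\bar k\le2\omega\Phi(\lambda)$.
Iterating from $\lambda=\eps$, we obtain
\[
\Phi(1/2)\le\omega^{i-1}(5+L)/2=:\eps'.
\]
Since $L=O(i)$, we have $\eps'\to0$ as $i\to\infty$.

Translate so that $c=\emptyset$ is optimal for $\lambda=1/2$.
Let $f=3^{k(w)}$ on $W$ and $f=0$ elsewhere, and put $b=1-1/(2\log3)\in(0,1)$.
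Then $\E_\pi f\le1$ and $\E_\pi f^b\ge1-\eps'$.
The expression $bf+1-b-f^b$ is non-negative and has mean at most $\eps'$.
Where $f\ge3$, it is at least a positive constant times $f$.
Hence the rich cells with $k(w)\ge1$ contain $O(\eps')R$ vertices.

So at least $(1-O(\eps+\eps'))R$ points of $A$ have size at most $t-1$.
Their sizes share a parity.
It must be that of $t-1$, since the other parity allows only $(1/3+o(1))R$ points.
Letting $i\to\infty$ completes the proof.
\end{proof}

\subsection{The exact bound}

Translate so that $c=\emptyset$ in Proposition~\ref{stability}, and put $m=|B(\emptyset)\setminus A|=o(R)$.
The set $A$ meets only the layers $\cL_\ell$ with $\ell$ odd.
For odd $\ell$ with $1\le\ell\le t$, let $A_\ell=A\cap\cL_\ell$.
We show that $\sum_\ell|A_\ell|\le m/2$ for large $n$.
Choose a constant $\ell_1\ge1/\eta$ with $32\sum_{\ell\ge\ell_1}e^{-\eta\ell}\le1/4$.

Let $\ell\ge\ell_1$.
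Take $s$ independent random permutations of the coordinates, where $s\ge1$ and $sm\le|\cL_{-1}|/2$.
Let $\cF$ be the union of the $s$ images of $A_\ell$, and let $\cG$ be the intersection of the $s$ images of $A\cap\cL_{-1}$.
These families are compatible, and $|\cG|\ge|\cL_{-1}|/2\ge N/8\ge e^{-\eta\ell}N$.
By Proposition~\ref{cross}, we always have $|\cF|<e^{-\eta\ell}N<|\cL_\ell|/2$.
On the other hand, $\E|\cF|\ge\frac12\min\{|\cL_\ell|,s|A_\ell|\}$.
Thus $s|A_\ell|\le2e^{-\eta\ell}N$.
If $m>0$ we can take $s\ge N/(16m)$, and if $m=0$ we can take $s$ arbitrarily large.
In both cases $|A_\ell|\le32e^{-\eta\ell}m$.
These layers therefore contribute at most $m/4$.

Let $\ell<\ell_1$ with $A_\ell\ne\emptyset$, and write $|A_\ell|=\binom u{3t-\ell}$ with $3t-\ell\le u\le n$.
A set in $\cL_{-\ell}$ that is disjoint from a member of $A_\ell$ lies in $B(\emptyset)\setminus A$.
Applying (KK) to the complements of the members of $A_\ell$, we get $m\ge\binom u{t-\ell}$.
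Since $m=o(R)$, this forces $n-u\to\infty$.
The ratio $\binom u{3t-\ell}/\binom u{t-\ell}$ is increasing in $u$ and is $O(1)$ at $u=n$.
It at least doubles when $u\le n-1$ is replaced by $u+1$.
Hence $|A_\ell|=o(m)$, and these boundedly many layers also contribute at most $m/4$.

As $A$ is closed under complementation,
\[
2R\le|A|\le2\Bigl(R-m+\sum_\ell|A_\ell|\Bigr)\le2R-m.
\]
So $m=0$, every $A_\ell$ is empty, and $A=B(\emptyset)\cup B([n])$.
Applying this in both parity classes proves the theorem. \qed

\section{Future Work}

Our argument uses compactness and provides no value for $n_0$.
In particular, it does not decide the case $n=40$ raised in \cite{IT}.
A quantitative form of Lemma~\ref{analytic} should make $n_0$ effective, but we expect the resulting bound to be far beyond the reach of computation.

\begin{prob}
Prove that $\alpha(\Omega_n)=a_n$ for the finitely many remaining multiples of $4$, and decide whether the sets \eqref{extremal} are always the only extremal examples.
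\end{prob}

\begin{thebibliography}{99}

\bibitem{AKKR} A. Akhiiarov, M. Koshelev, A. Kupavskii and A. Raigorodskii, A polynomial method over formal power series, arXiv:2610.39460.

\bibitem{BCT} G. Brassard, R. Cleve and A. Tapp, Cost of exactly simulating quantum entanglement with classical communication, Phys. Rev. Lett. 83 (1999), 1874--1877.

\bibitem{BCW} H. Buhrman, R. Cleve and A. Wigderson, Quantum vs.\ classical communication and computation, Proc. 30th STOC (1998), 63--68.

\bibitem{DF} I. Dinur and E. Friedgut, Intersecting families are essentially contained in juntas, Combin. Probab. Comput. 18 (2009), 107--122.

\bibitem{DK} P. Dodos and M. Karamanlis, Forbidden sparse intersections, arXiv:2303.16015.

\bibitem{EKL} D. Ellis, N. Keller and N. Lifshitz, Stability for the Complete Intersection Theorem, and the forbidden intersection problem of Erd\H{o}s and S\'os, arXiv:1604.06135.

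\bibitem{Frankl} P. Frankl, Orthogonal vectors in the $n$-dimensional cube and codes with missing distances, Combinatorica 6 (1986), 279--285.

\bibitem{FR} P. Frankl and V. R\"odl, Forbidden intersections, Trans. Amer. Math. Soc. 300 (1987), 259--286.

\bibitem{Friedgut} E. Friedgut, Boolean functions with low average sensitivity depend on few coordinates, Combinatorica 18 (1998), 27--35.

\bibitem{Galliard} V. Galliard, Classical pseudo-telepathy and colouring graphs, Diploma thesis, ETH Z\"urich, 2001.

\bibitem{IT} F. Ihringer and H. Tanaka, The independence number of the orthogonality graph in dimension $2^k$, arXiv:1901.04860.

\bibitem{JY} J. Jiang and C. Yang, Binary codes with a forbidden distance, arXiv:2611.04523.

\bibitem{KL} P. Keevash and E. Long, Frankl--R\"odl-type theorems for codes and permutations, Trans. Amer. Math. Soc. 369 (2017), 1147--1162.

\bibitem{KP} E. de Klerk and D. V. Pasechnik, A note on the stability number of an orthogonality graph, arXiv:math/0505038.

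\bibitem{KSZ} A. Kupavskii, A. Sagdeev and D. Zakharov, Cutting corners, arXiv:2211.17150.

\bibitem{Lovasz} L. Lov\'asz, Combinatorial Problems and Exercises, 2nd ed., North-Holland, 1993.

\bibitem{Marton} K. Marton, A simple proof of the blowing-up lemma, IEEE Trans. Inform. Theory 32 (1986), 445--446.

\bibitem{Newman} M. W. Newman, Independent sets and eigenspaces, Ph.D. thesis, University of Waterloo, 2004.

\bibitem{PW} Y. Polyanskiy and Y. Wu, Strong data-processing inequalities for channels and Bayesian networks, in: Convexity and Concentration, Springer, 2017, 211--249.

\bibitem{Ransford} T. Ransford, Potential Theory in the Complex Plane, Cambridge University Press, 1995.

\bibitem{RY} A. Rao and A. Yehudayoff, Anti-concentration and the exact gap-Hamming problem, arXiv:2201.01374.

\bibitem{Sam} A. Samorodnitsky, On the entropy of a noisy function, IEEE Trans. Inform. Theory 62 (2016), 5446--5464.

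\end{thebibliography}

\end{document}
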